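\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\operatorname{top}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Topological rigidity of H\'enon maps]{Automorphisms of $\C^2$ with finite entropy:\\ Topological rigidity of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

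\begin{abstract}
Polynomial H\'enon maps have finite positive entropy, whereas transcendental H\'enon maps have infinite entropy. We show that the polynomial H\'enon maps can be recognized, among all holomorphic automorphisms of $\C^2$, by their topological dynamics. An automorphism with finite positive entropy, whose orbits cannot go arbitrarily far from a compact set and then return, is holomorphically conjugate to a polynomial H\'enon map. In particular, this holds for any automorphism that is topologically conjugate to a polynomial H\'enon map.
\end{abstract}

\maketitle

\section{Introduction}

We say that a holomorphic automorphism $F$ of $\C^2$ has \emph{bounded excursions} if for every compact set $E$ there is a compact set $E'$ such that, for all $n\geq 0$,
$$
x\in E \ \text{ and }\ F^n(x)\in E\quad\Longrightarrow\quad F^j(x)\in E'\ \text{ for } 0\le j\le n.
$$
The main examples are the \emph{polynomial H\'enon maps}, by which we mean finite compositions of maps $(z,w)\mapsto (p(z)-aw,z)$, with $a\neq0$ and $p$ a polynomial of degree at least $2$.

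Arosio, Benini, Forn{\ae}ss and Peters \cite{ABFP3} proved that $(z,w)\mapsto (p(z)-aw,z)$ has infinite entropy whenever $p$ is a transcendental entire function. Within this family, finite entropy therefore forces the map to be polynomial. A general automorphism of $\C^2$ is given by no formula, and one would like to know whether its dynamics can still force it to be algebraic. We prove that it can:

\begin{thm}\label{thm:main}
Let $F$ be a holomorphic automorphism of $\C^2$ with bounded excursions, and suppose that $0<\htop(F)<\infty$. Then there is a holomorphic automorphism $\varphi$ of $\C^2$ such that $\varphi\circ F\circ\varphi^{-1}$ is a polynomial H\'enon map. In particular, $\htop(F)$ is the logarithm of an integer.
\end{thm}

Nothing is assumed about the growth of $F$, about its Jacobian, or about hyperbolicity. Since the hypotheses are invariant under topological conjugacy, we obtain the following.

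\begin{cor}\label{cor:top}
If a holomorphic automorphism of $\C^2$ is conjugate to a polynomial H\'enon map by a homeomorphism of $\C^2$, then it is holomorphically conjugate to a polynomial H\'enon map of the same degree.
\end{cor}

Theorem \ref{thm:main} can also be read as a statement about transcendental maps. If an automorphism of positive entropy is not polynomial in any global holomorphic coordinates, then either its entropy is infinite, or there is a compact set to which orbits return from arbitrarily far away. We do not know whether the first alternative always holds, that is, whether the assumption of bounded excursions can be dropped. Thus our result complements that of \cite{ABFP3} but does not contain it.

\medskip

Entropy was first related to algebraic degree by Gromov \cite{Gromov} and Yomdin \cite{Yomdin}. Friedland and Milnor \cite{FM} showed that a polynomial automorphism of $\C^2$ with positive entropy is conjugate to a polynomial H\'enon map, and Smillie \cite{Smillie} proved that the entropy of the latter is the logarithm of its degree. Dujardin \cite{Dujardin} extended this formula, together with the Green currents of Bedford and Smillie \cite{BS1}, to H\'enon-like maps of a bidisk.

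Cantat and Dujardin \cite{CD} proved that a holomorphic conjugacy between two polynomial H\'enon maps is polynomial. In other words, an automorphism of positive entropy preserves at most one structure of affine plane on $\C^2$. Theorem \ref{thm:main} is the corresponding existence statement. The closest algebraicity theorem we know is Demailly's characterization of affine varieties \cite{De85}. It assumes an exhaustion function with finite Monge--Amp\`ere mass and a curvature bound, neither of which is given in our setting.

\subsection{Outline of the proof}

Let $\lambda=e^{\htop(F)}$. The area of $F^n(D)$ in a ball, where $D$ is a holomorphic disk, grows at exponential rate at most $\lambda$. For birational maps of compact surfaces, the Hodge index theorem turns such growth rates into precise asymptotics \cite{DF,BFJ}. Our first step is a substitute for that theorem on $\C^2$. The intersection form on the forms $F^n_*\xi+F^{-n}_*\eta$, where $\xi$ and $\eta$ have compact support, has at most one positive direction up to a small error. The proof uses a non-K\"ahler metric adapted to $F^n$. From this we obtain Green currents $T^+$ and $T^-$ with continuous potentials and $T^+\wedge T^-\neq0$.

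We then consider the field $\KK$ of meromorphic functions $g$ for which the Nevanlinna characteristic of $g\circ F^n$ on each ball is $O(\lambda^{|n|})$. The Green currents show that $\KK$ has transcendence degree exactly two. Finally, the invariance of $\KK$ under $F$ yields functions in $\KK$ that blow up at infinity. These identify $\C^2$ with an algebraic surface whose function field is $\KK$.

\medskip

Section \ref{sec:prelim} contains the facts on entropy and $L^2$ estimates that we need. Theorem \ref{thm:main} is proved in section \ref{sec:proof}. In section \ref{sec:filtration} we deduce Corollary \ref{cor:top} and characterize H\'enon maps by their filtration. Section \ref{sec:examples} shows that the theorem fails for zero entropy and in dimension three.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=\frac{i}{\pi}\partial\bar\partial$ and $\beta=dd^c|x|^2$. The ball with center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. The \emph{mass} of a positive $(1,1)$-current $S$ on a set $E$ is $\int_ES\wedge\beta$. Plurisubharmonic (psh) functions are never identically $-\infty$. The letters $c,C$ denote positive constants that may change from line to line and do not depend on $n$.

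\subsection{Entropy}

As in \cite{ABFP3}, we use the following definition.

\begin{defn}
The \emph{topological entropy} $\htop(F)$ is the supremum of the topological entropies of the restrictions of $F$ to compact invariant sets. It is $0$ if there are no such sets.
\end{defn}

Until the end of section \ref{sec:proof}, the map $F$ satisfies the hypotheses of Theorem \ref{thm:main}, and
$$
\lambda:=e^{\htop(F)}\in(1,\infty).
$$
There is a non-empty compact invariant set, so after a translation \emph{we assume that the orbit $(F^n(0))_{n\in\Z}$ is bounded}.

\begin{lemma}\label{lem:distortion}
Let $E\subset\C^2$ be compact, let $\theta$ be a smooth form with compact support, and let $v$ be psh on $\C^2$. As $|n|\to\infty$ the following hold.
\begin{enumerate}
\item The coefficients of $F^n_*\theta$ on $E$ are $O(C^{|n|})$.
\item If $\theta$ has degree $4$, then $\int_E|v|\,|F^n_*\theta|=O(|n|)$.
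\item If the forward orbit of $x$ is bounded and $A$ is large enough, then the mean of $|v\circ F^n|$ over $B(x,A^{-n})$ is $O(n)$ as $n\to+\infty$. The same holds for $F^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orbit segments joining $\supp\theta$ and $E$ stay in a fixed compact set, so (1) follows from the chain rule. In (3) we take $A$ so large that the orbit of each point of $B(x,A^{-n})$ stays $2^{-n}$-close to that of $x$ up to time $n$.

In both (2) and (3) we are then integrating $|v|$ against measures $\nu_n$ of bounded mass, supported in a fixed compact set $E'$, with density at most $C^{|n|}$. Since $e^{c|v|}$ is integrable on $E'$ for some $c>0$, for large $K$ we get
$$
\int|v|\,d\nu_n\le K|n|\,\nu_n(E')+C^{|n|}\int_{E'\cap\{|v|>K|n|\}}|v|\,dV=O(|n|).\qedhere
$$
\end{proof}

A \emph{test form} will be a real smooth $(1,1)$-form with compact support. For test forms $\xi,\eta$ we set
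$$
\pair{\xi}{\eta}_n:=\int_{\C^2}F^n_*\xi\wedge\eta .
$$
A \emph{cutoff form} is a test form $\alpha=\chi^2\beta$, where $\chi$ is smooth, radial and compactly supported, and $0\le\chi\le1$. We write $\alpha_n:=F^n_*\alpha$ for $n\in\Z$. Every test form lies between $-C\alpha$ and $C\alpha$ for some cutoff form $\alpha$.

The next proposition follows from the arguments of Gromov and Yomdin.

\begin{prop}\label{prop:growth}
The supremum over all test forms $\xi,\eta$ of $\limsup_{n\to+\infty}|\pair{\xi}{\eta}_n|^{1/n}$ equals $\lambda$. It suffices to consider the case where $\xi=\eta$ is a cutoff form.
\end{prop}

\begin{proof}
The last assertion follows from positivity. Let $K\subset B_{R-1}$ be compact and invariant, and let $\alpha$ be a cutoff form equal to $\beta$ on $B_R$. The complex surface
$$
\{(x,F(x),\dots,F^{n-1}(x))\}\cap (B_R)^n
$$
has volume at most $C\sum_{0\le i,j<n}\pair{\alpha}{\alpha}_{|i-j|}$. For $\eps<1$, an $(n,\eps)$-separated subset of $K$ gives disjoint balls of radius $\eps/2$ centered on this surface. By Lelong's inequality each of them contains volume at least $c\eps^4$. Since $\lambda>1$, it follows that the supremum is at least $\lambda$.

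Conversely, let $\alpha$ be a cutoff form supported in $B_R$. By Fubini's theorem, $\pair{\alpha}{\alpha}_n$ is at most $C$ times the largest area of $F^n(L\cap B_R)\cap B_R$, where $L$ runs over the horizontal and vertical lines. Let $E$ be a compact set containing all orbit segments with endpoints in $B_R$, and let $E_n=\bigcap_{j=0}^nF^{-j}(E)$. Only the values of $F$ near $E$ matter here, so we may apply results on smooth self-maps of compact manifolds.

Given $\eps>0$, Yomdin's theorem \cite{Yomdin} provides $r>0$ with the following property: the image under $F^n$ of the part of $L$ in an $(n,r)$-Bowen ball centered in $E_n$ has area at most $Ce^{\eps n}$, uniformly in $L$ and in the center. Let $s_n$ be the maximal cardinality of an $(n,r)$-separated subset of $E_n$. Then $\pair{\alpha}{\alpha}_n\le Cs_ne^{\eps n}$. Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Walters} produces from these separated sets an invariant probability measure on $E$ with entropy at least $\limsup\frac1n\log s_n$. Its support is compact and invariant, so $\limsup\frac1n\log s_n\le\log\lambda$.
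\end{proof}

\subsection{$L^2$ estimates and the affine plane}

We use H\"ormander's theorem in the following form, see \cite[Section 4.4]{Hormander} and \cite{De82}.

\begin{thm}\label{thm:hormander}
Let $X$ be a Stein surface and let $g\colon X\to\C^2$ be locally biholomorphic. Give $X$ the metric $g^*\beta$, with volume form $dV_g$. Let $\phi$ be psh on $X$ with $dd^c\phi\ge a\,g^*\beta$, where $a\ge0$ is continuous. If $\theta$ is a smooth $\bar\partial$-closed $(0,1)$-form with compact support in $\{a>0\}$, then there is a function $k$ with $\bar\partial k=\theta$ and
$$
\int_X|k|^2e^{-\phi}\,dV_g\le C\int_Xa^{-1}|\theta|^2e^{-\phi}\,dV_g,
$$
where $C$ is an absolute constant.
\end{thm}

The last step of the proof relies on a theorem of Ramanujam \cite{Ramanujam}.

\begin{thm}\label{thm:ramanujam}
A smooth complex algebraic surface that is contractible and simply connected at infinity is algebraically isomorphic to the affine plane.
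\end{thm}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{An index inequality}

The numbers $\pair{\xi}{\eta}_{2n}$ can be as large as $\lambda^{2n}$, up to subexponential factors. We show that one linear condition lowers the upper bound to about $\lambda^n$.

\begin{prop}\label{prop:index}
Let $\VV$ be a finite-dimensional normed space of test forms, and let $\Lambda>\lambda$. There is a constant $C$ such that, for every $n\ge1$, there is a linear functional $\ell_n$ on $\VV\times\VV$ with
$$
\pair{\xi}{\eta}_{2n}\le C\Lambda^n\left(\|\xi\|^2+\|\eta\|^2\right)\quad\text{whenever }\ell_n(\xi,\eta)=0.
$$
\end{prop}

Fix a cutoff form $\alpha=\chi^2\beta$ equal to $\beta$ on the supports of all forms in $\VV$, and $R_0$ with $\supp\chi\subset B_{R_0}$. Since $F$ has bounded excursions and the orbit of $0$ is bounded, there are $A,R>1$ such that, for all $n\ge1$,
\begin{equation}\label{eq:core}
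F^n(\ov B_{R_0})\cap F^{-n}(\ov B_{R_0})\subset B_R,\qquad F^{\pm n}(B_{A^{-n}})\subset B_R.
\end{equation}
In the rest of this subsection $n\geq1$ is fixed, and
$$
\Gamma:=\alpha_n+\alpha_{-n}.
$$
Choose $\rho>4R$ with $\supp\Gamma\subset B_\rho$. We have no bound on $\rho$ in terms of $n$, so the estimates must be independent of $\rho$.

\begin{lemma}\label{lem:newton}
There is a smooth function $U$ on $\C^2$ such that $0\le U\le C\Lambda^n$ and $(\Gamma+dd^cU)\wedge\beta=0$ on $B_{4R}$.
\end{lemma}

\begin{proof}
Let $\nu=\chi_1\Gamma\wedge\beta$, where $\chi_1$ is a cutoff function equal to $1$ on $B_{4R}$ and supported in $B_{5R}$. We take for $U$ the Newtonian potential $c\int|x-y|^{-2}d\nu(y)$. Only the upper bound needs proof.

Fix $\Lambda_1\in(\lambda,\Lambda)$. By Proposition \ref{prop:growth}, the mass of $\Gamma$ on $B_{8R}$ is at most $C\Lambda_1^n$. So we may assume that $x\in B_{6R}$. Let $\chi_2$ be a cutoff function equal to $1$ on $B_{7R}$ and supported in $B_{8R}$. For $0<r\le1$ put $v(y)=\chi_2(y)\log(|y-x|^2+r^2)$. Then $dd^cv\ge\beta/(4r^2)$ on $B(x,r)$, and $dd^cv\ge-C\beta$ everywhere. Moreover $\int dd^cv\wedge\Gamma=\int v\,dd^c\Gamma$, and the total variation of $dd^c\Gamma$ is at most twice that of $dd^c\alpha$. Hence
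$$
\nu(B(x,r))\le Cr^2\left(\Lambda_1^n+\log(1/r)\right).
$$
By Lemma \ref{lem:distortion}, the density of $\nu$ is at most $C_0^n$ for some $C_0>1$, so the ball $B(x,C_0^{-n})$ contributes $O(1)$ to $U(x)$. Summing over the $O(n)$ remaining dyadic shells gives $U(x)\le Cn(\Lambda_1^n+n)\le C\Lambda^n$.
\end{proof}

The next lemma constructs a Hermitian metric together with a barrier.

\begin{lemma}\label{lem:barrier}
There are a smooth positive definite $(1,1)$-form $\omega$ on $\ov B_\rho$, equal to $\beta$ on $\ov B_{2R}$, and a smooth function $\Phi$ on $\ov B_\rho\setminus B_R$, such that
$$
0\le\Phi\le C\Lambda^n\qquad\text{and}\qquad(\Gamma+dd^c\Phi)\wedge\omega\le0.
$$
\end{lemma}

\begin{proof}
Regard $\chi$ as a function of the radius. Let $b_0\colon\R\to\R$ be the solution of $b_0''(t)=-4e^{2t}\chi(e^t)^2$ that vanishes for large $t$, and put $b(x)=b_0(\log|x|)$. Then $b$ is smooth on $\C^2\setminus\{0\}$ and supported in $B_{R_0}$. It satisfies
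$$
-C\left(1+\log^+(1/|x|)\right)\le b(x)\le0.
$$
The form $\alpha+dd^cb$ restricts to zero on every punctured complex line through the origin, so it is nowhere positive definite.

On $\{|x|\ge R\}$ define $\Psi=b\circ F^{-n}+b\circ F^{n}$. By the second inclusion in \eqref{eq:core}, $\Psi$ is smooth and $-Cn\le\Psi\le0$. By the first inclusion, near each point of $\{|x|\geq R\}$ the form $\Gamma+dd^c\Psi$ coincides with one of the two forms $F^{\pm n}_*(\alpha+dd^cb)$. So it is nowhere positive definite.

Choose $M=C\Lambda^n\ge100$ such that $U$ and $|\Psi|$ are at most $M/100$, and set
$$
\Phi_0=U+M\left(1-\frac{R^2}{|x|^2}\right),\qquad\Phi_1=\Psi+M_1,\qquad D=\Phi_0-\Phi_1.
$$
Here $M_1\in(0.8M,0.85M)$ is chosen by Sard's theorem so that $0$ is a regular value of $D$. We have $D<0$ for $R\le|x|\le2R$, and $D>0$ for $|x|\ge3R$. Since $|x|^{-2}$ is harmonic, $(\Gamma+dd^c\Phi_0)\wedge\beta=0$ for $R\le|x|<4R$.

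We smooth the minimum of $\Phi_0$ and $\Phi_1$ by setting
$$
\Phi^\tau=-\tau\log\left(e^{-\Phi_0/\tau}+e^{-\Phi_1/\tau}\right),\qquad \tau>0.
$$
With $t=(1+e^{D/\tau})^{-1}$ we have
\begin{equation}\label{eq:softmin}
dd^c\Phi^\tau=t\,dd^c\Phi_0+(1-t)\,dd^c\Phi_1-\frac{t(1-t)}{\tau}\,dD\wedge d^cD.
\end{equation}
We claim that, for small $\tau$, the form $\Gamma+dd^c\Phi^\tau-\rho^{-2}\beta$ has a negative eigenvalue at every point of $\ov B_\rho\setminus B_R$. Otherwise it is semipositive along sequences $\tau_k\to0$ and $x_k\to x$, and we may assume that the corresponding values of $t$ converge to some $t_\infty$. The last term in \eqref{eq:softmin} is seminegative, and each of the three possible cases is contradictory.
\begin{itemize}
\item If $t_\infty=0$, then $\Gamma+dd^c\Psi$ is positive definite at $x$.
\item If $t_\infty=1$, then $\Gamma+dd^c\Phi_0$ is positive definite at $x$. But $D(x)\le0$, so $|x|<3R$ and this form has trace zero.
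\item If $0<t_\infty<1$, then $D(x)=0$, so $dD(x)\neq0$. The last term in \eqref{eq:softmin} then has an eigenvalue tending to $-\infty$, while the other terms stay bounded.
\end{itemize}

Put $\Phi=\Phi^\tau+2-|x|^2/\rho^2$ with $\tau$ small. Then $0\le\Phi\le M$. On $\{R\le|x|\le2R\}$ we have $\Phi^\tau\to\Phi_0$ in $C^2$ as $\tau\to0$, so $(\Gamma+dd^c\Phi)\wedge\beta<0$ on this shell and near it. By the claim, near any other point there is a constant positive definite form $\omega'$ with $(\Gamma+dd^c\Phi)\wedge\omega'<0$. Gluing these forms and $\beta$ by a partition of unity gives $\omega$.
\end{proof}

We now follow the classical proof of the index theorem, which Buchdahl \cite{Buchdahl} adapted to compact surfaces with non-K\"ahler metrics.

\begin{proof}[Proof of Proposition \ref{prop:index}]
For $\xi,\eta\in\VV$ let $\gamma=F^n_*\xi+F^{-n}_*\eta$. Let $\psi\in C^\infty(\ov B_\rho)$ be the unique solution of the elliptic Dirichlet problem
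$$
dd^c\psi\wedge\omega=\gamma\wedge\omega\ \text{ in }B_\rho,\qquad\psi=0\ \text{ on }\partial B_\rho.
$$
Define $\ell_n(\xi,\eta)=\psi(0)$, and assume that $\psi(0)=0$. After rescaling the norm of $\VV$, we may assume that every form in its unit ball lies between $-\alpha$ and $\alpha$. By homogeneity it suffices to bound $\pair{\xi}{\eta}_{2n}$ by $C\Lambda^n$ when $\|\xi\|,\|\eta\|\le1$. In that case $-\Gamma\le\gamma\le\Gamma$.

Let $M=C\Lambda^n$ bound both $U$ and $\Phi$, and let $s=\sup_{B_R}|\psi|$. On $B_\rho\setminus \ov B_R$ we have $dd^c(\pm\psi-\Phi)\wedge\omega\ge0$. The maximum principle therefore gives
$$
|\psi|\le s+M\quad\text{on }B_\rho.
$$
Let $H$ be the harmonic function on $B_{2R}$ with the same boundary values as $\psi$. Since $\omega=\beta$ on $B_{2R}$, the maximum principle also gives $|\psi-H|\le U\le M$ there. The harmonic functions $s+M\pm H$ are non-negative, and they are at least $s$ at the origin. By Harnack's inequality they are at least $cs$ on $B_R$. Thus $s\le(s+M-cs)+M$, and we conclude that
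$$
\sup_{B_\rho}|\psi|\le C\Lambda^n.
$$

The real $(1,1)$-form $\gamma-dd^c\psi$ has trace zero with respect to $\omega$, so $(\gamma-dd^c\psi)^2\le0$ pointwise. Write $\psi=(|x|^2-\rho^2)\psi_1$ near $\partial B_\rho$. By Stokes' theorem,
$$
\int_{B_\rho}(dd^c\psi)^2=\int_{\partial B_\rho}\psi_1^2\,d^c|x|^2\wedge\beta\ge0.
$$
Therefore
$$
\int\gamma^2\le2\int\gamma\wedge dd^c\psi=2\int\psi\,dd^c\gamma\le2\sup|\psi|\left(\int|dd^c\xi|+\int|dd^c\eta|\right)\le C\Lambda^n.
$$
Since $\int\gamma^2=2\pair{\xi}{\eta}_{2n}+\int\xi^2+\int\eta^2$, the proposition follows.
\end{proof}

\begin{cor}\label{cor:det}
For all test forms $\xi_1,\xi_2,\eta_1,\eta_2$ we have, as $n\to+\infty$,
$$
\pair{\xi_1}{\eta_1}_n\pair{\xi_2}{\eta_2}_n-\pair{\xi_1}{\eta_2}_n\pair{\xi_2}{\eta_1}_n=O(\lambda^{1.6n}).
$$
\end{cor}

\begin{proof}
Take $\Lambda=\lambda^{16/15}$. Let $\sigma_1\ge\sigma_2$ be the singular values of the matrix $(\pair{\xi_i}{\eta_j}_{2n})$, with left and right unit singular vectors $x^k$ and $y^k$. For a unit vector $s\in\R^2$ put
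$$
\xi=\sum_{i,k}s_kx^k_i\xi_i,\qquad \eta=\sum_{j,k}s_ky^k_j\eta_j.
$$
Then $\pair{\xi}{\eta}_{2n}=\sigma_1s_1^2+\sigma_2s_2^2\ge\sigma_2$. We can choose $s$ with $\ell_n(\xi,\eta)=0$, so $\sigma_2\le C\Lambda^n$. Proposition \ref{prop:growth} gives $\sigma_1\le C\Lambda^{2n}$, so the determinant is $O(\Lambda^{3n})=O(\lambda^{3.2n})$. This settles even indices. For odd indices replace $\xi_i$ by $F_*\xi_i$.
\end{proof}

\subsection{Green currents}

By Proposition \ref{prop:growth} we can fix, for the rest of the proof, a cutoff form $\alpha=\chi^2\beta$ that equals $\beta$ near the orbit of $0$ and satisfies
$$
\limsup_{n\to+\infty} c_n^{1/n}>\lambda^{0.95},\qquad\text{where } c_n:=\pair{\alpha}{\alpha}_n>0.
$$
The goal of this subsection is the following result.

\begin{prop}\label{prop:green}
The limits $T^\pm=\lim_{n\to+\infty}\lambda^{-n}\alpha_{\mp n}$ exist. They are closed positive currents, and $F^*T^\pm=\lambda^{\pm1}T^\pm$. Their potentials $u^\pm$ are continuous, and $T^+\wedge T^-\neq0$.
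\end{prop}

\begin{lemma}\label{lem:convergence}
The limits $T^\pm$ exist, and $\int T^\pm\wedge\alpha>0$.
\end{lemma}

\begin{proof}
Let $q_n=c_n/c_{n-1}$. Corollary \ref{cor:det}, applied to the pairs $(\alpha,F_*\alpha)$ and $(\alpha,F^*\alpha)$, gives
\begin{equation}\label{eq:ratios}
\frac{q_{n+1}}{q_n}=\frac{c_{n+1}c_{n-1}}{c_n^2}=1+O\left(\frac{\lambda^{1.6n}}{c_n^2}\right).
\end{equation}
The sequence $\lambda^{-0.95n}c_n$ is unbounded. Considering its record values, we find arbitrarily large $N$ with $c_N\ge\lambda^{0.95N}$ and $q_N\ge\lambda^{0.95}$.

As long as $q_N,\dots,q_n\ge\lambda^{0.9}$, we have $c_n\ge\lambda^{0.9n}$, and the right side of \eqref{eq:ratios} is $1+O(\lambda^{-0.2n})$. If $N$ is large, every product of these factors is at least $\lambda^{-0.05}$. By induction, $q_n\ge\lambda^{0.9}$ for all $n\ge N$. It follows that $q_n$ converges exponentially fast to some $q\ge\lambda^{0.9}$, and that $q^{-n}c_n$ has a positive finite limit.

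Let $\xi,\eta$ be test forms. The pairs $(\alpha,F_*\alpha)$ and $(\alpha,\eta)$ give
$$
\frac{\pair{\alpha}{\eta}_{n+1}}{c_{n+1}}-\frac{\pair{\alpha}{\eta}_n}{c_n}=O(\lambda^{-0.2n}),
$$
so $q^{-n}\pair{\alpha}{\eta}_n$ converges. In the same way $q^{-n}\pair{\xi}{\alpha}_n$ converges. The pairs $(\alpha,\xi)$ and $(\alpha,\eta)$ now give $\pair{\xi}{\eta}_n=O(q^n)$. Hence $q=\lambda$ by Proposition \ref{prop:growth}, and the lemma follows.
\end{proof}

In particular, $\alpha_n$ has mass $O(\lambda^{|n|})$ on each compact set. The first part of the next lemma is an argument of Bedford and Smillie \cite{BS3}.

\begin{lemma}\label{lem:closed}
The currents $T^\pm$ are closed. Let $\kappa$ be a smooth function with compact support, and let $v$ be a psh function on $\C^2$ that is finite and continuous near $\supp d\kappa$. Then
$$
\lim_{n\to+\infty}\lambda^{-n}\int\kappa\,dd^cv\wedge\alpha_{\mp n}=\int v\,dd^c\kappa\wedge T^\pm.
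$$
\end{lemma}

\begin{proof}
We have $\bar\partial\alpha=2\chi\,\bar\partial\chi\wedge\beta$. For a continuous $(1,0)$-form $\theta$ with compact support, the Cauchy--Schwarz inequality gives
$$
\left|\int\theta\wedge\bar\partial\alpha_n\right|^2\le4\int i\theta\wedge\bar\theta\wedge\alpha_n\cdot\int i\partial\chi\wedge\bar\partial\chi\wedge\beta.
$$
So $\partial\alpha_n$ and $\bar\partial\alpha_n$ have total variation $O(\lambda^{|n|/2})$ on compact sets, and $T^\pm$ are closed.

Now expand $\int\kappa\,dd^cv\wedge\alpha_n=\int v\,dd^c(\kappa\alpha_n)$. The terms containing first derivatives of both $\kappa$ and $\alpha_n$ are $O(\lambda^{|n|/2})$, because $v$ is bounded on $\supp d\kappa$. The term $\int\kappa v\,dd^c\alpha_n$ is $O(|n|)$ by Lemma \ref{lem:distortion}. The remaining term $\int v\,dd^c\kappa\wedge\alpha_n$ gives the stated limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:green}]
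The invariance is clear from the definition. Write $T^\pm=dd^cu^\pm$ with $u^\pm$ psh on $\C^2$. Then $u^+\circ F=\lambda u^++h$ with $h$ pluriharmonic, and hence
\begin{equation}\label{eq:potential}
\lambda^{-n}u^+\circ F^n=u^++\sum_{j=0}^{n-1}\lambda^{-j-1}h\circ F^j.
\end{equation}
Each $x\in\supp T^+$ is a limit of points $x_n$ with $F^n(x_n)\in\supp\alpha$. Since the excursions are bounded, we obtain:
\begin{equation}\label{eq:support}
\text{if $E\subset\supp T^+$ is bounded, then $\textstyle\bigcup_{n\ge0}F^n(E)$ is bounded.}
\end{equation}

Let $x\in\supp T^+$. Take the mean of \eqref{eq:potential} over $B(x,A^{-n})$, with $A$ large, and let $n\to\infty$. The left side tends to $0$ by Lemma \ref{lem:distortion}, and the mean of $u^+$ tends to $u^+(x)$. Therefore
$$
u^+(x)=-\sum_{j\ge0}\lambda^{-j-1}h(F^j(x)).
$$
By \eqref{eq:support}, the restriction of $u^+$ to $\supp T^+$ is finite and continuous. This set is the support of the Riesz measure of $u^+$. The continuity principle for subharmonic functions \cite[Theorem 1.7]{Landkof} shows that $u^+$ is continuous on $\C^2$. The same argument applies to $u^-$.

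For $n\geq0$ the measure $\lambda^{-n}T^+\wedge\alpha_n=F^n_*(T^+\wedge\alpha)$ has mass $\int T^+\wedge\alpha>0$. By \eqref{eq:support} it is supported in a compact set independent of $n$. If $\kappa=1$ on this set, then Lemma \ref{lem:closed} with $v=u^+$ gives $\int\kappa\,T^+\wedge T^-=\int T^+\wedge\alpha>0$.
\end{proof}

From now on $u:=u^++u^-$. We will use the non-vanishing of $T^+\wedge T^-$ in the following form.

\begin{lemma}\label{lem:modification}
There are a continuous psh function $\tilde u$ that equals $u$ outside a compact set, a ball $N$ with center $x_0$, and $\eps>0$, such that $dd^c\tilde u\ge\eps\beta$ on $N$.
\end{lemma}

\begin{proof}
The measure $(dd^cu)^2\ge2T^+\wedge T^-$ charges some ball $B_r$. Let $\hat u\ge u$ be the continuous psh solution of $(dd^c\hat u)^2=0$ in $B_r$ with boundary values $u$, see \cite{BT}. Then $\hat u(x_0)>u(x_0)$ at some point $x_0$. For small $\eps$, take $\tilde u=\max\{u,\hat u+\eps(|x|^2-r^2-1)\}$ on $B_r$, and $\tilde u=u$ elsewhere.
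\end{proof}

\subsection{Functions of finite degree}

For a locally integrable function $v$ on $\C^2$ and $n\in\Z$, let $m_n^R(v)$ be the mean of $v\circ F^n$ over $B_R$. Fix $R_1$ with $\supp\alpha\subset B_{R_1/2}$.

\begin{defn}
We say that $v$ has \emph{finite degree} if for every $R$ there is $C_R$ such that $m_n^R(v)\le C_R\lambda^{|n|}$ for all $n\in\Z$. We then put
$$
\deg v:=\limsup_{|n|\to\infty}\lambda^{-|n|}m_n^{R_1}(v).
$$
We denote by $\KK$ the set of quotients $f_1/f_0$ of entire functions, with $f_0\not\equiv0$, for which $\log\|(f_0,f_1)\|$ has finite degree.
\end{defn}

The set $\KK$ is a field. It is invariant under composition with $F^{\pm1}$, because $m_n^R(v\circ F)=m_{n+1}^R(v)$. In this subsection we prove:

\begin{prop}\label{prop:field}
There are entire functions $f_0,f_1,f_2$ without common factor such that $\log\|(f_0,f_1,f_2)\|$ has finite degree, the functions $g_i=f_i/f_0$ satisfy $dg_1\wedge dg_2\not\equiv0$, and $\KK$ is a finite extension of $\C(g_1,g_2)$.
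\end{prop}

We first record some properties of the means. If $v$ is psh, then $m_n^R(v)$ increases with $R$. Lemma \ref{lem:distortion}(3) at the origin therefore gives
\begin{equation}\label{eq:lower}
m_n^R(v)\ge-O(|n|).
\end{equation}
Consequently, dividing a tuple $f$ of entire functions by a common factor keeps $\log\|f\|$ of finite degree and does not increase its degree.

The Riesz mass of a subharmonic function on $B_{R/2}$ is at most a constant times the difference of its means over $B_R$ and $B_{R/2}$. For psh $v$ we thus have
\begin{equation}\label{eq:mass}
\int_{B_{R/2}}dd^c(v\circ F^n)\wedge\beta\le C(R)\,m_n^R(v)+O(|n|),
\end{equation}
where $C(R)$ does not depend on $v$.

If $h$ is pluriharmonic, then $m_n^R(h)=h(F^n(0))$ is bounded. Together with the functional equations of $u^\pm$, this shows that $u$ has finite degree. Similarly, the mean of $\log|\Jac F^n|$ over $B_R$ equals $\log|\Jac F^n(0)|$, which is $O(|n|)$.

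The next lemma is a version of Siegel's counting argument \cite{Siegel}.

\begin{lemma}\label{lem:siegel}
There is a constant $C_0$ with the following property. If the entire functions $f_0,\dots,f_r$ are linearly independent and $\log\|f\|$ has finite degree, then
$$
r\le C_0\left(1+\deg\log\|f\|\right)^2.
$$
\end{lemma}

\begin{proof}
After dividing by the greatest common divisor, we may assume that the common zeros of the $f_i$ form a discrete set. Choose a cutoff function $0\le\kappa\le1$, equal to $1$ near $\ov N\cup\supp(\tilde u-u)$, such that $\supp d\kappa$ avoids this discrete set. By linear algebra, some non-zero linear combination $P$ of the $f_i$ vanishes to order at least $\lfloor\sqrt r\rfloor$ at $x_0$.

For $K>0$ let $v=\max\{\log|P|,\log\|f\|-K\}$. This function is psh, it is finite and continuous near $\supp d\kappa$, and $v\le\log\|f\|+O(1)$. Since
$$
\int\kappa\,dd^cv\wedge\alpha_n\le\int dd^c(v\circ F^n)\wedge\alpha,
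$$
Lemma \ref{lem:closed} and \eqref{eq:mass} give
$$
\int v\,dd^c\kappa\wedge dd^cu\le2C(R_1)\deg\log\|f\|.
$$
Near $\supp d\kappa$ we have $u=\tilde u$, and $v$ equals the continuous psh function $v_j=\max\{v,-j\}$ for large $j$. So the left side equals
$$
\int v_j\,dd^c\kappa\wedge dd^c\tilde u=\int\kappa\,dd^cv_j\wedge dd^c\tilde u\ge\eps\int_Ndd^cv_j\wedge\beta.
$$
Letting $j\to\infty$ and then $K\to\infty$, we find that the mass of $dd^c\log|P|$ on $N$ is at most $2\eps^{-1}C(R_1)\deg\log\|f\|$. By Lelong's inequality this mass is at least $c\lfloor\sqrt r\rfloor$, where $c$ depends only on $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:field}]
Let $\kappa$ be a cutoff function supported in $N$ and equal to $1$ near $x_0$. For large $m$ the weight $\phi=2m\tilde u+6\kappa\log|x-x_0|$ is psh, and $dd^c\phi\ge\beta$ on $N$. Apply Theorem \ref{thm:hormander} on $\C^2$ to the forms $\bar\partial\kappa$, $\bar\partial(\kappa z)$ and $\bar\partial(\kappa w)$. The solutions vanish to order at least $2$ at $x_0$. Subtracting them from $\kappa$, $\kappa z$ and $\kappa w$, we obtain entire functions $f=(f_0,f_1,f_2)$ with the same $1$-jets at $x_0$ as $1,z,w$, and with
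$$
I:=\int_{\C^2}\|f\|^2e^{-2mu}\,dV<\infty.
$$
In particular $dg_1\wedge dg_2\not\equiv0$. Since $F^n$ is injective,
$$
\int_{B_R}\left(\|f\|^2e^{-2mu}\right)\circ F^n\,|\Jac F^n|^2\,dV\le I.
$$
The concavity of the logarithm gives $m_n^R(\log\|f\|)\le m\cdot m_n^R(u)+O(|n|)$. So $\log\|f\|$ has finite degree. We divide $f$ by its greatest common divisor.

Let $k=k_1/k_0\in\KK$, and suppose that $1,k,\dots,k^{s-1}$ are linearly independent over $\C(g_1,g_2)$. For $p\geq1$, the monomials $g_1^ig_2^jk^l$ with $i+j\le p$ and $l<s$ are linearly independent over $\C$. Multiply them by $f_0^pk_0^s$ and apply Lemma \ref{lem:siegel}. This gives
$$
\tfrac12sp^2\le C_0\left(1+p\deg\log\|f\|+s\deg\log\|(k_0,k_1)\|\right)^2.
$$
Letting $p\to\infty$, we get $s\le2C_0(\deg\log\|f\|)^2$. So the elements of $\KK$ are algebraic of uniformly bounded degree over $\C(g_1,g_2)$. By the primitive element theorem, the extension is finite.
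\end{proof}

\subsection{The algebraic structure}

We now know that $F$ induces a birational map of a projective surface. It remains to exclude that $\C^2$ lies in this surface as a transcendental open set, such as a Fatou--Bieberbach domain.

Let $f=(f_0,f_1,f_2)$ and $g=(g_1,g_2)$ be as in Proposition \ref{prop:field}. Put
$$
W=\det(f,\partial_zf,\partial_wf),\qquad\sigma=f_0W,\qquad X=\C^2\setminus\{\sigma=0\}.
$$
We have $\Jac g=W/f_0^3$, and the $f_i$ have no common factor. So $X$ is precisely the set of points near which $g$ is holomorphic and invertible.

\begin{prop}\label{prop:affine}
There is a biholomorphism $\Theta$ from $X$ onto a smooth affine algebraic surface $V$ such that $\Theta^*\C(V)=\KK$.
\end{prop}

For $x\in X$, let $\delta(x)$ be the largest $r\le(1+|g(x)|)^{-1}$ such that $g$ has an inverse branch $B(g(x),r)\to X$ sending $g(x)$ to $x$. In the local coordinates $g$, the function $\delta$ is $1$-Lipschitz. Since $X$ is Stein, Oka's theorem shows that $-\log\delta$ is psh on $X$. For this, and for the use of holomorphic functions bounded by powers of $1/\delta$, see \cite{JP}.

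\begin{lemma}\label{lem:sigma}
On each bounded subset of $X$ we have $\delta\ge c|\sigma|^5$. The function $\log|\sigma|$ has finite degree.
\end{lemma}

\begin{proof}
Let $x$ lie in a bounded subset of $X$, and put $s=|\sigma(x)|$. Both $|f_0(x)|$ and $|W(x)|$ are at least $cs$. It follows that $|g(x)|$ and $\|Dg(x)^{-1}\|$ are at most $C/s$, and that $\|D^2g\|\le C/s^3$ on a ball $B(x,cs)$. Hence $g$ is injective on a ball $B(x,cs^4)$, whose image contains a ball $B(g(x),cs^5)$. This proves the first assertion.

For the second it suffices to consider $\log|W|$. Fix $R$, and let $v_n=\log\|f\circ F^n\|$. By \eqref{eq:mass}, the current $dd^cv_n$ has mass $O(\lambda^{|n|})$ on $B_{3R}$. It therefore has a psh potential $v_n'$ on $B_{2R}$ with $L^1$ norm $O(\lambda^{|n|})$. Write $v_n-v_n'=\operatorname{Re}G_n$ with $G_n$ holomorphic. Taking means over $B_{2R}$, we see that $\operatorname{Re}G_n(0)\le C\lambda^{|n|}$.

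The triple $e^{-G_n}f\circ F^n$ has norm $e^{v_n'}\le\exp(C\lambda^{|n|})$ on $B_{3R/2}$. Its Wronskian is $e^{-3G_n}(W\circ F^n)\Jac F^n$. By Cauchy's estimates,
$$
\log|W\circ F^n|+\log|\Jac F^n|\le3\operatorname{Re}G_n+C\lambda^{|n|}\quad\text{on }B_R.
$$
Taking means over $B_R$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:delta}
The function $-\log\delta$ has finite degree.
\end{lemma}

\begin{proof}
The components of $g\circ F^{-1}$ belong to $\KK$, so they are algebraic over $\C(g_1,g_2)$. The germs $S=g\circ F^{-1}\circ g^{-1}$ are therefore branches of a single algebraic map, whose Jacobian is not identically zero. Choose a non-zero polynomial $P$ such that all branches continue holomorphically, with non-vanishing Jacobian, along all paths in $\{P\neq0\}$. Put
$$
e(\zeta)=\frac{\min\{1,|P(\zeta)|\}}{1+|\zeta|},\qquad\zeta\in\C^2.
$$
The components of $S$ satisfy monic equations with coefficients in $\C[\zeta,1/P]$, so they are bounded by a constant times a power of $1/e$. By Cauchy's estimates there is $m\ge1$ such that, whenever $P(\zeta)\neq0$, every branch is defined and $Ce(\zeta)^{-m}$-Lipschitz on $B(\zeta,c\,e(\zeta)^m)$.

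Suppose that $x$ and $F(x)$ lie in $X$, and that $\zeta=g(F(x))$ satisfies $P(\zeta)\neq0$. Let $g_x^{-1}$ be the inverse branch of $g$ through $x$, and let $S$ be the branch determined by $F(x)$, so that $S(\zeta)=g(x)$. Then $F\circ g_x^{-1}\circ S$ is defined and locally biholomorphic on $B(\zeta,c\,e(\zeta)^m\delta(x))$. Near $\zeta$ it is the inverse branch of $g$ through $F(x)$. By the identity principle it is an inverse branch on the whole ball, and so it takes values in $X$. Thus
$$
\delta(F(x))\ge c\,e(g(F(x)))^m\,\delta(x)
$$
for almost every $x$. Iterating, we obtain almost everywhere
\begin{equation}\label{eq:delta}
-\log\delta\circ F^n\le-\log\delta+\sum_{j=1}^n\left(C-m\log e\circ g\circ F^j\right),\qquad n\ge1.
\end{equation}

Let $\tilde P$ be the homogenization of $P$, and $p$ its degree. Then
$$
-\log e\circ g\le(p+1)\log\|f\|-\log|f_0\tilde P(f)|+C.
$$
By \eqref{eq:lower} this function has finite degree. Moreover $-\log\delta$ is locally integrable on $\C^2$ by Lemma \ref{lem:sigma}. Taking means in \eqref{eq:delta} and summing a geometric series gives $m_n^R(-\log\delta)\le C_R\lambda^n$. For negative $n$ we argue in the same way with $F^{-1}$.
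\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:affine}]
Let $\HH$ be the Hilbert space of holomorphic functions $h$ on $X$ with
$$
\|h\|^2:=\int_X|h|^2\delta^{17}\,dV_g<\infty.
$$
The submean inequality on balls of radius $\delta/2$ gives $|h|\le C\|h\|\delta^{-11}$. By Lemma \ref{lem:sigma}, the function $\sigma^{55}h$ extends to an entire function. For any $h_1,\dots,h_r\in\HH$ we have
$$
\log\|\sigma^{55}(1,h_1,\dots,h_r)\|\le55\log|\sigma|-11\log\delta+O(1).
$$
By Lemmas \ref{lem:sigma} and \ref{lem:delta} the right side has finite degree, and its degree does not depend on the $h_i$. It follows that $\HH\subset\KK$, and Lemma \ref{lem:siegel} shows that $\HH$ has finite dimension.

We claim that for each $x\in X$ there is $h\in\HH$ such that
\begin{equation}\label{eq:peak}
h(x)=1,\qquad h=0\ \text{ on } g^{-1}(g(x))\setminus\{x\},\qquad\|h\|^2\le C\delta(x).
\end{equation}
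Here and below the fibers of $g$ are taken in $X$. Put $\zeta=g(x)$ and $t=\delta(x)$. Let $\kappa$ be a cutoff function supported in the sheet through $x$ over $B(\zeta,t/2)$, equal to $1$ on the part over $B(\zeta,t/4)$, with $|\bar\partial\kappa|\le C/t$. The weight
$$
\phi=-11\log\delta+4\log|g-\zeta|+\log(1+|g|^2)
$$
satisfies $dd^c\phi\ge\delta^4g^*\beta$. Theorem \ref{thm:hormander} gives $k$ with $\bar\partial k=\bar\partial\kappa$ and
$$
\int_X|k|^2e^{-\phi}\,dV_g\le C\,t^{-4}\cdot t^{-2}\cdot t^{7}\cdot t^4=Ct^5.
$$
Since $|g-\zeta|^{-4}$ is not locally integrable at the points of $g^{-1}(\zeta)$, the function $k$ vanishes there. The inequalities $1+|g|\le 1/\delta$ and $|g-\zeta|\le2/(t\delta)$ give $e^{-\phi}\ge c\,t^4\delta^{17}$. Hence $h=\kappa-k$ satisfies \eqref{eq:peak}.

Let $h_1,\dots,h_r$ be an orthonormal basis of $\HH$, and let
$$
\Theta=(g_1,g_2,h_1,\dots,h_r)\colon X\to\C^{r+2}.
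$$
By \eqref{eq:peak}, $\Theta$ is an injective immersion and $\sum|h_i|^2\ge c/\delta$. Its components lie in $\KK$, so the Zariski closure $V$ of its image is an irreducible surface. The projection of $V$ to the first two coordinates is generically finite. Thus the fibers of $g$ over a dense subset of $\C^2$ have bounded cardinality. Since $g$ is a local homeomorphism, the same holds for all fibers.

It follows that the sets $\{\delta\ge t\}$, $t>0$, are compact. Indeed, let $(x_j)$ be a sequence in such a set. The points $g(x_j)$ are bounded, and we may assume that they converge to some $\zeta$. For large $j$, the point $x_j$ lies in one of the finitely many sheets over $B(\zeta,t/2)$, so a subsequence converges in $X$.

Hence $\Theta$ is a proper embedding. Its image is a closed analytic surface in the irreducible surface $V$, so it equals $V$.

Finally, every $k\in\KK$ is a meromorphic function on $V$ that is algebraic over $\C(V)$. Its minimal polynomial defines a connected unramified covering of a Zariski open subset of $V$, and $k$ is a section of this covering. So the covering has degree one, and $k$ is rational.
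\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z=\{\sigma=0\}$. Defining functions of the irreducible components of $Z$ give linearly independent classes in $H^1(X,\R)$. Since $X\cong V$ is algebraic, $Z$ has only finitely many components.

Let $Y$ be a smooth projective compactification of $V$. The map $\Theta$ extends to a meromorphic map from $\C^2$ to $Y$. Suppose that it contracts a component of $Z$ to a point. This point lies outside $V$, since $\Theta^{-1}\colon V\to X$ is continuous. Blowing it up strictly lowers the order of vanishing of the Jacobian of $\Theta$ along that component. After finitely many blow-ups we may therefore assume that $\Theta$ contracts no curve.

Let $G$ be the normalization of the graph of $\Theta$ in $\C^2\times Y$. The projection $G\to Y$ has discrete fibers, so it is open. It is injective outside an analytic curve, hence everywhere. Thus it identifies $G$ with an open subset of $Y$ containing $V$.

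The other projection $G\to\C^2$ is a proper modification of smooth surfaces. Its exceptional curves are components of $Y\setminus V$, so it is a finite composition of point blow-ups. We contract these curves in $Y$ by Castelnuovo's criterion. This gives a smooth projective surface $Y'$ and open inclusions
$$
V\subset\C^2\subset Y',
$$
where $V$ is Zariski open in $Y'$.

Let $D$ be the union of the irreducible curves in $Y'\setminus V$ that do not meet $\C^2$. By Thullen's theorem, a holomorphic function that extends across one point of an irreducible curve extends across all of it. Together with Hartogs' theorem, this shows that the coordinate functions of $\C^2$ extend holomorphically to $Y'\setminus D$. A point of $Y'\setminus D$ outside $\C^2$ would be the limit of a sequence tending to infinity in $\C^2$, which is therefore impossible. So $\C^2=Y'\setminus D$ is a smooth algebraic surface with function field $\KK$.

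By Theorem \ref{thm:ramanujam} this surface is isomorphic to the affine plane. In other words, there is a holomorphic automorphism $\varphi=(\varphi_1,\varphi_2)$ of $\C^2$ with $\KK=\C(\varphi_1,\varphi_2)$. Since $\KK$ is invariant, the components of $\varphi\circ F^{\pm1}\circ\varphi^{-1}$ are rational. They are also entire, so they are polynomials. The entropy is positive, so by \cite{FM} a further polynomial conjugation gives a polynomial H\'enon map. Its degree is $\lambda$ by \cite{Smillie}.
\end{proof}

\section{Filtrations and topological conjugacy}\label{sec:filtration}

The study of polynomial H\'enon maps starts from their filtration \cite{FM,HO}, which is not available for transcendental H\'enon maps \cite{ABFP1}. We show that even a weak form of it characterizes the polynomial case.

\begin{defn}
An automorphism $F$ of $\C^k$ has a \emph{filtration} if $\C^k=Q^-\cup Q\cup Q^+$, where $Q$ is compact and, as $n\to+\infty$, the iterates $F^{n}$ tend to infinity uniformly on $Q^+$ and the iterates $F^{-n}$ tend to infinity uniformly on $Q^-$.
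\end{defn}

\begin{lemma}\label{lem:filtration}
An automorphism with a filtration has bounded excursions and finite entropy.
\end{lemma}

\begin{proof}
Let $E$ be compact, and choose $m$ such that $F^{\pm j}(Q^\pm)\cap E=\varnothing$ for all $j>m$. Suppose that $x$ and $F^n(x)$ lie in $E$, and let $0\le j\le n$. If $F^j(x)\in Q^-$ then $j\le m$, and if $F^j(x)\in Q^+$ then $n-j\le m$. So the orbit segment is contained in $Q\cup\bigcup_{|j|\le m}F^j(E)$.

Every compact invariant set lies in the compact set $\bigcap_{j\in\Z} F^j(Q)$. The map $F$ is Lipschitz on this set, so its entropy is finite.
\end{proof}

\begin{thm}\label{thm:equivalence}
For a holomorphic automorphism $F$ of $\C^2$ with positive entropy, the following are equivalent:
\begin{enumerate}
\item $F$ is holomorphically conjugate to a polynomial H\'enon map;
\item $F$ is topologically conjugate to a polynomial H\'enon map;
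\item $F$ has a filtration;
\item $F$ has bounded excursions and finite entropy.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2). Polynomial H\'enon maps have a filtration, and a homeomorphism of $\C^2$ carries filtrations to filtrations, so (2) implies (3). Lemma \ref{lem:filtration} shows that (3) implies (4), and Theorem \ref{thm:main} shows that (4) implies (1).
\end{proof}

Corollary \ref{cor:top} follows, since the entropy is a topological invariant and determines the degree. By \cite{CD}, the H\'enon map in (1) is unique up to polynomial conjugacy.

\section{Zero entropy and higher dimension}\label{sec:examples}

A polynomial automorphism has constant Jacobian determinant. So an automorphism whose Jacobian takes different values at two fixed points is not holomorphically conjugate to a polynomial one. This gives two limits to possible extensions of Theorem \ref{thm:main}.

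\begin{example}
Let $F(z,w)=(z,e^zw)$. Along each orbit $z$ is constant and $|w|$ is monotone, so $F$ has bounded excursions. A compact invariant set lies in $\{w=0\}\cup\{\operatorname{Re}z=0\}$. On its intersection with either piece, the Lipschitz constant of $F^n$ grows at most linearly, so $\htop(F)=0$. The Jacobian at the fixed point $(z,0)$ is $e^z$. Hence the assumption of positive entropy cannot be removed.
\end{example}

\begin{example}
Let $H(z,w)=(z^2-w,z)$, with its usual filtration. Thus $Q$ is a closed bidisk, $H(Q)\subset Q\cup Q^+$ and $H(Q^+)\subset Q^+$. Choose $c\in\R$ such that $|e^{z+c}|\ge2$ on $Q$, and define an automorphism of $\C^3$ by
$$
F(z,w,t)=\left(H(z,w),e^{z+c}t\right).
$$
The three sets
$$
Q^-\times\C,\qquad Q\times\{|t|\le1\},\qquad (Q^+\times\C)\cup(Q\times\{|t|>1\})
$$
form a filtration for $F$. Only the uniform escape from $Q\times\{|t|>1\}$ needs checking. Suppose that at time $n$ the first two coordinates of such an orbit lie in a given compact set. Then they have spent a bounded number of steps outside $Q$, all within a bounded set. So $|t|$ is at least a constant times $2^n$.

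By Lemma \ref{lem:filtration}, $F$ has bounded excursions. Its compact invariant sets lie in $\{t=0\}$, so $\htop(F)=\log2$. The Jacobians at the fixed points $(0,0,0)$ and $(2,2,0)$ are $e^c$ and $e^{c+2}$. Hence in dimension three the hypotheses of Theorem \ref{thm:main} do not force an automorphism to be conjugate to a polynomial one.
\end{example}

\end{document}
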